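\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Pic}{\mathrm{Pic}}

\newtheorem{defi}{Definition}
\newtheorem{teo}{Theorem}
\newtheorem{pred}{Proposition}

\title{The Beauville--Catanese problem for dg algebras\\
and the order of the Serre functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a smooth and proper dg algebra $A$ over $\bbC$ and an
abelian variety of its derived autoequivalences. We show that the
loci on which the twisted Hochschild homology of $A$ jumps are finite
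unions of torsion translates of abelian subvarieties. This extends
the theorem of Green, Lazarsfeld and Simpson to all smooth and proper
dg algebras. We deduce that $A$ is fractionally Calabi--Yau as soon
as a power of its Serre functor lies, up to a shift, in such an
abelian variety.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective variety. M.~Green and
R.~Lazarsfeld \cite{GL} proved that the loci in $\Pic^0(X)$ on which
the cohomology of a line bundle jumps are unions of translates of
abelian subvarieties. A.~Beauville \cite{Bea} and F.~Catanese
conjectured that these are translates by torsion points. C.~Simpson
\cite{Sim} proved the conjecture, and R.~Pink and D.~Roessler
\cite{PR} gave a second proof by reduction modulo $p$. The result is
closely tied to abundance \cite{CKP}. For instance, it implies the
theorem of Y.~Kawamata \cite{Kaw} that a numerically trivial canonical
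bundle of $X$ is torsion.

Both statements make sense for a smooth and proper dg algebra $A$.
Line bundles become invertible bimodules $M$, their Hodge cohomology
becomes the Hochschild homology $\HH_{\bullet}(A,M)$, and the canonical
bundle becomes the Serre bimodule. The known proofs do not carry over.
Simpson's argument needs the variety of local systems. The argument of
Pink and Roessler needs the Deligne--Illusie decomposition of the
de Rham complex \cite{DI}.

In this paper we solve the Beauville--Catanese problem for every
smooth and proper dg algebra and every abelian variety of its
autoequivalences (Theorem \ref{main}). We then prove a noncommutative
form of Kawamata's theorem (Theorem \ref{serre}). We do not assume
that $A$ comes from a variety. To our knowledge, neither result was
known in this generality, even for admissible subcategories of derived
categories of varieties. We do \emph{not} settle the case in which the
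Serre functor lies in an affine group of autoequivalences. That case
includes the question whether twisted fractionally Calabi--Yau
algebras are fractionally Calabi--Yau \cite{CDIM}, \cite{HI}.

We follow the strategy of \cite{PR}. The new step is an inequality
between the Hochschild homology of a bimodule in characteristic zero
and that of its $p$-th tensor power in characteristic $p$ (Theorem
\ref{ineq}). The closest earlier result is due to R.~Lipshitz and
D.~Treumann \cite{LT}. They compare $\HH_{\bullet}(A,M)$ with
$\HH_{\bullet}(A,M\otimes_A M)$ over $\mathbb{F}_2$, under a hypothesis on $A$
which they call $\pi$-formality. Our use of the cyclotomic Frobenius
follows A.~Mathew's proof \cite{Mat} of the degeneration theorem of
D.~Kaledin \cite{Kal}. The passage between the two characteristics
uses the relative topological Hochschild homology of B.~Bhatt,
M.~Morrow and P.~Scholze \cite[Section 11]{BMS}.

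The paper is arranged as follows. Section 2 fixes notation and states
the results which we quote. In Section 3 we define the jump loci and
formulate the two main theorems. The inequality is proved in Section 4.
Sections 5 and 6 contain the proofs of Theorems \ref{main} and
\ref{serre}. In the concluding section we discuss related work and
the limits of the method. The Appendix contains two elementary facts
about families.

\section{Preliminaries}

All tensor products are derived. Let $R$ be a commutative ring and $A$
a dg algebra over $R$. A \emph{bimodule} is a module over
$A^e=A\otimes_R A^{op}$. The algebra $A$ is \emph{proper} if it is
perfect over $R$, and \emph{smooth} if it is perfect over $A^e$. We
write $M^{\otimes j}$ for the $j$-th tensor power of $M$ over $A$. The
notation $M\sim N$ means that $M\cong N[n]$ in the derived category
for some $n\in\bbZ$.

Let $A$ be smooth and proper. Then a bimodule is perfect if and only
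if it is perfect over $R$ \cite{TV}. For perfect $M$ and $N$, the
complexes
$$
\HH(A/R,M)=A\otimes_{A^e}M\,,\qquad \RHom_{A^e}(M,N)
$$
are perfect over $R$ and commute with base change. If $R$ is a field,
we put
\begin{equation}
h_i(A,M)=\dim_R\HH_i(A/R,M)\,,\qquad h(A,M)=\sum_i h_i(A,M)\,.
\end{equation}

Over a field, the Serre bimodule $S$ is the linear dual of $A$. It is
invertible, with inverse $\RHom_{A^e}(A,A^e)$ \cite{Shk}, and it
commutes up to isomorphism with every invertible bimodule. The formula
for the inverse gives
\begin{equation}
\label{duality}
\HH_i(A,S^{-1}\otimes_A N)\cong\Ext^{-i}_{A^e}(A,N)\,.
\end{equation}
The algebra $A$ is \emph{fractionally Calabi--Yau} if
$S^{\otimes n}\sim A$ for some $n>0$.

By a theorem of B.~To\"en \cite{To}, a smooth and proper dg algebra
over $\bbC$ is obtained by base change from a smooth and proper dg
algebra over a finitely generated subring of $\bbC$.

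A closed subset of a commutative algebraic group over $\bbC$ is called
\emph{completely linear} if it is a finite union of translates of
abelian subvarieties by torsion points. We need the following
criterion.

\begin{teo}[R.~Pink and D.~Roessler, {\cite[Section 2]{PR}}]
\label{PR}
Let $R\subset\bbC$ be a finitely generated subring, $B$ an abelian
scheme over $R$, and $Z\subset B$ a closed subset. Suppose that for
every closed point $s\in\Spec R$ we have $p\cdot Z_s\subset Z_s$,
where $p$ is the residue characteristic of $s$. Then $Z_{\bbC}$ is
completely linear.
\end{teo}

\subsection{Topological Hochschild homology with coefficients}

Let $\bbS$ be the sphere spectrum and $C_p$ the cyclic group of prime
order $p$. The superscript $tC_p$ denotes the Tate construction. For a
ring spectrum $A$ and an $A$-bimodule spectrum $M$ we have the cyclic
bar constructions over $\bbS$
$$
\THH(A,M)=\big|M\otimes A^{\otimes\bullet}\big|\,,\qquad
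\THH^{(p)}(A,M)=\big|(M\otimes A^{\otimes\bullet})^{\otimes p}\big|\,.
$$
The second one is the spectrum $\THH(A,M^{\otimes p})$, with $C_p$
acting by rotation. We use the following known facts.

\begin{enumerate}
\item[(T1)] Both constructions are symmetric monoidal functors of the
pair $(A,M)$, and they commute with geometric realizations. Hence, if
$A$ and $M$ are linear over a commutative ring $R$, they are modules
over $\THH(R)$, equivariantly in the second case. For a map $R\to R'$
of commutative rings,
$$
\THH(A,M)\otimes_{\THH(R)}\THH(R')\simeq
\THH(A\otimes_R R',M\otimes_R R')\,,
$$
$$
\THH(A,M)\otimes_{\THH(R)}R\simeq\HH(A/R,M)\,.
$$

\item[(T2)] The Tate diagonal induces a map
$$
\varphi_M:\THH(A,M)\to\THH^{(p)}(A,M)^{tC_p}
$$
which is natural in the pair $(A,M)$ \cite{KMN}. For $M=A$ it is the
cyclotomic Frobenius of \cite{NS}.

\item[(T3)] With $\deg\sigma=2$ and $\deg u=-2$ we have
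\cite[Section IV.4]{NS}
$$
\pi_*\THH(\Fp)=\Fp[\sigma]\,,\qquad
\pi_*\THH(\Fp)^{hS^1}=\bbZ_p[\sigma,u]/(\sigma u-p)\,,
$$
$$
\pi_*\THH(\Fp)^{tC_p}=\Fp[u^{\pm1}]\,.
$$
The canonical maps from the second ring to the first and the third
send $\sigma$ to $\sigma$ and $u$ to $u$, respectively. The Frobenius
of $\THH(\Fp)$ is an isomorphism on $\pi_n$ for $n\ge0$.

\item[(T4)] If $V$ is a localization of an \'etale $\bbZ$-algebra,
then $\pi_*\THH(V)=V\otimes_{\bbZ}\pi_*\THH(\bbZ)$ \cite{GH}.
\end{enumerate}

We also need a change of rings. Let $A$ be an $R$-algebra and $X$ an
$(A,R)$-bimodule spectrum. The natural map
\begin{equation}
\label{change}
\THH(R,X)\to\THH(A,X\otimes_R A)
\end{equation}
is an equivalence. Indeed, both sides preserve colimits in $X$, and
for $X=A\otimes_{\bbS}R$ the map is the identity of $A$.

\begin{pred}
\label{free}
Let $A$ be a dg algebra over a commutative ring $R$. The map of pairs
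$(R,A)\to(A,A\otimes_R A)$ given by the unit and by
$a\mapsto a\otimes1$ induces equivalences on $\THH$ and on
$\THH^{(p)}$. If $A$ is proper and $M$ is a perfect bimodule, then
$\THH(A,M)$ is a perfect $\THH(R)$-module.
\end{pred}
\noindent{\bf Proof.} Let $X_j$ be the $j$-fold tensor power of $A$
over $R$, with $A$ acting from the left on the first factor. The
$j$-th tensor power of $A\otimes_R A$ over $A$ is $X_j\otimes_R A$.
The map in question is therefore (\ref{change}) for $X=X_1$ and
$X=X_p$. In particular,
$$
\THH(A,A\otimes_R A)\simeq\THH(R,A)\simeq\THH(R)\otimes_R A
$$
as $\THH(R)$-modules. This module is perfect if $A$ is proper. The
last claim follows because $\THH(A,-)$ is exact and $M$ lies in the
thick subcategory generated by $A\otimes_R A$. $\Box$

\section{Jump loci of a dg algebra}

Let $A$ be a smooth and proper dg algebra over $\bbC$, and let $G$ be
an algebraic group over $\bbC$, not necessarily connected.

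\begin{defi}
\label{family}
A \emph{multiplicative family} on $G$ is a collection of perfect
bimodules $M_g$, $g\in G(\bbC)$, with the following properties.
\begin{enumerate}
\item $M_g\otimes_A M_{g'}\sim M_{gg'}$ for all $g,g'$.
\item There are an affine scheme $U$ of finite type, a flat surjective
morphism $q:U\to G$, and a perfect $A^e\otimes\mathcal{O}(U)$-module
$\cM$ such that $\cM_u\cong M_{q(u)}$ for all $u\in U(\bbC)$.
\end{enumerate}
\end{defi}

The derived autoequivalences of $A$ form a group scheme locally of
finite type \cite{TV}, and every algebraic subgroup of it carries such
a family. The cover $U$ is allowed because a universal bimodule need
not exist on $G$ itself.

We define the jump loci by
\begin{equation}
\Sigma_m=\{g:\ h(A,M_g)\ge m\}\,,\qquad
\Sigma_{i,m}=\{g:\ h_i(A,M_g)\ge m\}\,.
\end{equation}
They are closed, since the Hochschild complex of $\cM$ is perfect on
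$U$ and $q$ is open and surjective. Our main result is the following.

\begin{teo}
\label{main}
Let $A$ be a smooth and proper dg algebra over $\bbC$ with a
multiplicative family on $G$.
\begin{enumerate}
\item If $G$ is commutative and proper, for example an abelian
variety, then all the loci $\Sigma_m$ and $\Sigma_{i,m}$ are
completely linear.
\item For arbitrary $G$ and any homomorphism $\rho:G\to B$ to an
abelian variety, the Zariski closure of $\rho(\Sigma_m)$ is completely
linear.
\end{enumerate}
\end{teo}

It has the following consequence for the Serre bimodule.

\begin{teo}
\label{serre}
Let $A$ be a smooth and proper dg algebra over $\bbC$. Let $\{M_a\}$ be
a multiplicative family on an abelian variety $B$, with $M_0\cong A$.
If $S^{\otimes\ell}\sim M_c$ for some $\ell>0$ and $c\in B$, then $A$
is fractionally Calabi--Yau.
\end{teo}

In particular, suppose that the identity component of the
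autoequivalence group of $A$ is an abelian variety. Then $A$ is
fractionally Calabi--Yau if and only if some positive power of $S$
lies, up to a shift, in this component.

\medskip
\noindent{\bf Example.} Let $A$ be the endomorphism dg algebra of a
generator of $\mathrm{Perf}(X)$, where $X$ is a smooth projective
variety. Tensoring with line bundles gives a multiplicative family on
$\Pic^0(X)$, and
$$
\HH_i(A,M_L)=\bigoplus_j H^j(X,\Omega^{i+j}_X\otimes L)\,.
$$
In this case Theorem \ref{main} is the theorem of Green, Lazarsfeld
and Simpson for these sums. If $K_X$ is numerically trivial, a power of
it lies in $\Pic^0(X)$, and Theorem \ref{serre} is Kawamata's theorem.

\section{An inequality for tensor powers}

In this section $V$ is the local ring of an \'etale $\bbZ$-algebra at a
maximal ideal. Thus $V$ is a discrete valuation ring whose uniformizer
is a prime number $p$. Its residue field $k$ is finite, and its
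fraction field $K$ is a number field.

\begin{teo}
\label{ineq}
Let $A$ be a smooth and proper dg algebra over $V$ and $M$ a perfect
bimodule. Then
\begin{equation}
h(A_K,M_K)\le h(A_k,M_k^{\otimes p})\,.
\end{equation}
\end{teo}

We place an intermediate number between the two sides. Let $A$ be a
proper dg algebra over $\Fp$ and $M$ a perfect bimodule. By Proposition
\ref{free} and (T3), $\pi_*\THH(A,M)$ is a finitely generated graded
$\Fp[\sigma]$-module. We denote its rank by $r(A,M)$. For all large
$n$ and every fixed odd $d$ we have
\begin{equation}
\label{rank}
\dim\pi_n\THH(A,M)+\dim\pi_{n+d}\THH(A,M)=r(A,M)\,.
\end{equation}

\begin{pred}
\label{upper}
If $A$ is smooth and proper over $\Fp$ and $M$ is perfect, then
$r(A,M)\le h(A,M^{\otimes p})$.
\end{pred}
\noindent{\bf Proof.} Put $X=\THH^{(p)}(A,M)$. We first show that
$\varphi_M$ induces isomorphisms
\begin{equation}
\label{segal}
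\pi_n\THH(A,M)\cong\pi_nX^{tC_p}\,,\qquad n\gg0\,.
\end{equation}

The functor $M\mapsto\THH^{(p)}(A,M)^{tC_p}$ is exact, by the argument
of \cite[Proposition III.1.1]{NS}. Namely, a cofiber sequence
$M'\to M\to M''$ gives a finite equivariant filtration on
$\THH^{(p)}(A,M)$. Its extreme quotients are $\THH^{(p)}(A,M')$ and
$\THH^{(p)}(A,M'')$. The other quotients are sums indexed by the
non-constant words of length $p$ in $M'$ and $M''$. The group $C_p$
permutes these words freely, so their Tate constructions vanish.

Consequently, the bimodules $M$ for which the fiber of $\varphi_M$ is
bounded above form a thick subcategory. It suffices to show that this
subcategory contains $A\otimes_{\Fp}A$. By Proposition \ref{free} and
the naturality of $\varphi$, we may replace the pair
$(A,A\otimes_{\Fp}A)$ by the pair $(\Fp,A)$. As a bimodule over $\Fp$,
the complex $A$ is a finite sum of shifts of $\Fp$. Using exactness
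again, we are reduced to the pair $(\Fp,\Fp)$, which is covered by
(T3). This proves (\ref{segal}).

Now let $Y=X\otimes_{\THH(\Fp)}\Fp$. By (T1), $Y$ is the complex
$\HH(A/\Fp,M^{\otimes p})$ with an action of $C_p$. The class
$\sigma\in\pi_2\THH(\Fp)^{hS^1}$ gives an equivariant cofiber sequence
of $\THH(\Fp)$-modules
$$
\THH(\Fp)[2]\stackrel{\sigma}{\longrightarrow}\THH(\Fp)
\longrightarrow\Fp\,.
$$
Tensoring with $X$ and applying the Tate construction, we get a cofiber
sequence
$$
X^{tC_p}[2]\stackrel{\sigma}{\longrightarrow}X^{tC_p}
\longrightarrow Y^{tC_p}\,.
$$
In $\pi_*\THH(\Fp)^{tC_p}$ we have $\sigma u=p=0$, and $u$ is
invertible. Hence the first map is zero on homotopy groups, and we have
short exact sequences
$$
0\to\pi_nX^{tC_p}\to\pi_nY^{tC_p}\to\pi_{n-3}X^{tC_p}\to0\,.
$$
By (\ref{rank}) and (\ref{segal}), $\dim\pi_nY^{tC_p}=r(A,M)$ for
$n\gg0$.

On the other hand, $Y$ has only finitely many non-zero homotopy groups.
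So $\pi_nY^{tC_p}$ has a finite filtration whose quotients are
subquotients of the Tate cohomology groups
$\widehat H^{\,j-n}(C_p,\pi_jY)$, one for each $j$. Each of these
groups is a subquotient of $\pi_jY$. Therefore
$\dim\pi_nY^{tC_p}\le h(A,M^{\otimes p})$. $\Box$

\begin{pred}
\label{lower}
In the setting of Theorem \ref{ineq}, regard $A_k$ as an algebra over
$\Fp$. Then
$$
r(A_k,M_k)\ge[k:\Fp]\cdot h(A_K,M_K)\,.
$$
\end{pred}
\noindent{\bf Proof.} The field $k$ is finite \'etale over $\Fp$. So
$A_k$ is smooth and proper over $\Fp$, and $M_k$ remains perfect.

Let $\bbS[z]$ be the spherical monoid ring of the natural numbers.
We map it to $\bbZ$ by $z\mapsto p$ and to $\bbS$ by $z\mapsto0$. Then
$\Fp=\bbZ\otimes_{\bbS[z]}\bbS$. Put
$$
E=\THH(\bbZ)\otimes_{\THH(\bbS[z])}\bbS[z]
\simeq\bbZ\otimes_{\bbZ\otimes_{\bbS[z]}\bbZ}\bbZ\,.
$$
This ring spectrum has three properties.

First, it is connective with $\pi_0E=\bbZ$, and its homotopy groups
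are finitely generated. Indeed, $\bbZ\otimes_{\bbS[z]}\bbZ$ is the
cofiber of $z\otimes1-1\otimes z$ on $\bbZ\otimes_{\bbS}\bbZ$. So its
homotopy groups are finitely generated, and this passes to the bar
construction.

Second, $E\otimes\bbQ=\HH(\bbQ/\bbQ[z])$ has homotopy $\bbQ$ in every
even degree $\ge0$, and zero in the other degrees.

Third,
\begin{equation}
\label{modp}
E\otimes_{\bbS[z]}\bbS\simeq
\THH(\bbZ)\otimes_{\THH(\bbS[z])}\bbS\simeq\THH(\Fp)\,.
\end{equation}

Consider the spectrum
$$
P=\THH(A,M)\otimes_{\THH(\bbZ)}E\,.
$$
By Proposition \ref{free}, it is a perfect module over
$\THH(V)\otimes_{\THH(\bbZ)}E$. By (T4) and the flatness of $V$, this
ring has homotopy groups $V\otimes_{\bbZ}\pi_*E$. Hence every $\pi_nP$
is a finitely generated $V$-module.

Since $\THH(\bbZ)\otimes\bbQ=\bbQ$ and $K$ is \'etale over $\bbQ$, we
have
$$
P\otimes\bbQ\simeq\HH(A_K/K,M_K)\otimes_{\bbQ}(E\otimes\bbQ)\,.
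$$
Thus, for $n\gg0$,
\begin{equation}
\label{generic}
\mathrm{rank}_V\,\pi_nP+\mathrm{rank}_V\,\pi_{n+1}P=h(A_K,M_K)\,.
\end{equation}

By (\ref{modp}) and (T1), the cofiber of $z$ on $P$ is
$\THH(A_k,M_k)$. The element $z$ acts on homotopy groups as $p$. So
$\pi_nP/p$ embeds in $\pi_n\THH(A_k,M_k)$. As $\pi_nP$ is finitely
generated over $V$,
$$
\dim_{\Fp}\pi_n\THH(A_k,M_k)\ge[k:\Fp]\cdot\mathrm{rank}_V\,\pi_nP\,.
$$
The claim now follows from (\ref{rank}) and (\ref{generic}). $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{ineq}.} Since $k$ is \'etale over
$\Fp$, we have
$$
\HH(A_k/\Fp,M_k^{\otimes p})\simeq\HH(A_k/k,M_k^{\otimes p})\,.
$$
Apply Propositions \ref{upper} and \ref{lower} to $A_k$, and divide by
$[k:\Fp]$. $\Box$

\section{Proof of Theorem \ref{main}}

We begin with the second statement.

Choose a finitely generated subring $R\subset\bbC$ over which $A$, $G$,
$q:U\to G$, $\cM$ and $\rho:G\to B$ are defined. We denote the models
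over $R$ by the same letters. We may assume that $A$ is smooth and
proper over $R$, that $q$ is flat and surjective, and that $B$ is an
abelian scheme. After inverting one element of $R$, we may also assume
the following.

\begin{enumerate}
\item[(a)] The ring $R$ is smooth over $\bbZ$.

\item[(b)] For geometric points $u,v,w$ of $U$ over the same geometric
point of $\Spec R$, we have $\cM_u\cong\cM_v$ if $q(u)=q(v)$, and
$\cM_u\otimes_A\cM_v\sim\cM_w$ if $q(u)q(v)=q(w)$.

\item[(c)] The scheme $U$ is a finite union of locally closed
subschemes which are smooth over $R$ and on each of which the function
$u\mapsto h(A_u,\cM_u)$ is constant.
\end{enumerate}

Property (a) is generic smoothness. For (b), apply Proposition
\ref{constr} of the Appendix to the schemes of pairs and triples in
question. The set of points where (b) fails is constructible, and by
Definition \ref{family} it misses the generic fiber over $R$. Its image
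in $\Spec R$ is therefore contained in a proper closed subset. For
(c), choose such a stratification over the fraction field of $R$,
which has characteristic zero, and spread it out.

By (b), the function in (c) descends to an upper semicontinuous
function $h$ on the scheme $G$. Let $\Sigma\subset G$ be the closed set
on which $h\ge m$. Its base change to $\bbC$ is $\Sigma_m$. Let $Z$ be
the closure of $\rho(\Sigma)$ in $B$. After one more localization of
$R$, the fiber $Z_s$ is the closure of $\rho(\Sigma_s)$ for every
$s\in\Spec R$ \cite[9.5.3]{EGA}.

Let $s$ be a closed point of $\Spec R$, of residue characteristic $p$,
and let $g$ be a closed point of $\Sigma_s$. We claim that
\begin{equation}
\label{power}
g^p\in\Sigma_s\,.
\end{equation}
Choose a closed point $u\in U$ over $g$, and let $T$ be a stratum from
(c) containing it. By (a), $T$ is smooth over $\bbZ$. Proposition
\ref{lift} gives a ring $V$ as in Section 4 and a morphism
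$\Spec V\to T$ which sends the closed point to $u$. Pull $A$ and $\cM$
back to $V$, and call the pullback of $\cM$ simply $M$. Both points of
$\Spec V$ map to the same stratum, so
$$
h(A_K,M_K)=h(g)\ge m\,.
$$
By (b), over $\bar k$ the bimodule $M_k^{\otimes p}$ is a shift of the
bimodule attached to $g^p$. Theorem \ref{ineq} now gives
$$
h(g^p)=h(A_k,M_k^{\otimes p})\ge h(A_K,M_K)\ge m\,,
$$
which proves (\ref{power}).

Closed points are dense in $\Sigma_s$, and $\rho(g^p)=p\cdot\rho(g)$.
Hence $p\cdot Z_s\subset Z_s$ for every closed point $s$. By Theorem
\ref{PR}, the set $Z_{\bbC}$ is completely linear. This set is the
closure of $\rho(\Sigma_m)$, so the second statement is proved.

We turn to the first statement and return to working over $\bbC$. Let
$G$ be commutative and proper. Its identity component is an abelian
variety, hence divisible, so $G$ is the product of this component and
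a finite abelian group. Therefore $G$ embeds as a closed subgroup in
an abelian variety. Applying the second statement to this embedding,
we see that every $\Sigma_m$ is completely linear.

Let $Y$ be an irreducible component of $\Sigma_{i,m}$, and let $m'$ be
the generic value of $h$ on $Y$. Choose an irreducible component $Y'$
of $\Sigma_{m'}$ containing $Y$. By semicontinuity, the generic value
of each $h_j$ on $Y'$ is at most its generic value on $Y$. The sum of
these values is at least $m'$ on $Y'$ and equals $m'$ on $Y$. So the
generic values agree for every $j$. It follows that
$Y'\subset\Sigma_{i,m}$, and hence $Y=Y'$. Thus $Y$ is a torsion
translate of an abelian subvariety, and Theorem \ref{main} is proved.
$\Box$

\section{Proof of Theorem \ref{serre}}

The argument is modeled on the deduction of Kawamata's theorem from
Simpson's. We first place $S^{-1}$ itself in a multiplicative family.

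All the bimodules $M_a$ are invertible, since $M_0\cong A$. Choose
$b\in B$ with $\ell b=c$, and put $T=S\otimes_A M_{-b}$. The Serre
bimodule commutes with invertible bimodules, so
$$
T^{\otimes\ell}\sim A\,,\qquad T\otimes_A M_a\sim M_a\otimes_A T\,.
$$
Hence the bimodules
$$
N_{(a,j)}=M_a\otimes_A T^{\otimes j}\,,\qquad a\in B\,,\quad 0\le j<\ell\,,
$$
form a multiplicative family on the proper commutative group
$G=B\times\bbZ/\ell\bbZ$. For $x=(-b,-1)$ and $a\in B$ we have
$N_{x+a}\sim S^{-1}\otimes_A M_a$. By (\ref{duality}),
\begin{equation}
\label{ext}
h(A,N_{x+a})=\sum_i\dim\Ext^i_{A^e}(A,M_a)\,.
\end{equation}

Let $m=h(A,N_x)$. By Theorem \ref{main}, there is an abelian subvariety
$B'\subset B$ such that $x+B'$ is contained in $\Sigma_m$ and contains
a torsion point $x+b'$. We claim that
\begin{equation}
\label{trivial}
M_a\sim A\qquad\text{for all } a\in B'\,.
\end{equation}

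Let $q:U\to B$ and $\cM$ be as in Definition \ref{family}. Let $U'$ be
the preimage of $B'$ with its reduced structure, and let $u\in U'$ be
a point over $0$. Consider the perfect complex $\RHom_{A^e}(A,\cM)$ on
$U'$. By (\ref{ext}), the total cohomology of its fibers has dimension
at least $m$ everywhere, and exactly $m$ at $u$. The dimension in each
degree is upper semicontinuous, so all these dimensions are constant
near $u$. Since $U'$ is reduced, the cohomology sheaves are locally
free near $u$ and commute with base change.

Consequently, an isomorphism $A\to\cM_u$ extends to a morphism over a
neighborhood of $u$. Its cone is perfect and vanishes at $u$, so it
vanishes near $u$. The map $U'\to B'$ is open. Thus $M_a\cong A$ for
all $a$ in a non-empty open subset $O\subset B'$. Since $O+O=B'$, this
proves (\ref{trivial}).

Let $n$ be the order of $x+b'$. By (\ref{trivial}) we have
$S^{-1}\sim N_x\sim N_{x+b'}$. Therefore
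$$
(S^{-1})^{\otimes n}\sim N_{n(x+b')}=N_0\cong A\,,
$$
and $A$ is fractionally Calabi--Yau. $\Box$

\section{Concluding remarks}

For $M=A$, Theorem \ref{ineq} gives no information, but Proposition
\ref{lower} does. It shows that the homotopy of $\THH(A_k)$ has no
$\sigma$-torsion whenever the Hochschild homology of $A$ over $V$ has
no $p$-torsion. Absence of $\sigma$-torsion is the form which
Kaledin's degeneration theorem takes in \cite{Mat}. Theorem \ref{ineq}
may thus be viewed as a version of that theorem with coefficients.
Unlike the inequality in \cite{LT}, it requires a lift of both the
algebra and the bimodule.

Fractionally Calabi--Yau categories are studied in \cite{Kuz}. The
recent paper \cite{BGW} by C.~Brav, Y.~Gao and Z.~Wang uses the
cyclotomic Frobenius to bound their dimension and their Hochschild
cohomology. There the relation $S^{\otimes n}\sim A$ is a hypothesis,
while Theorem \ref{serre} produces such a relation. The results of
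\cite{BGW} therefore apply to all algebras covered by Theorem
\ref{serre}.

Finally, we explain why the method stops at affine groups. Inclusion
(\ref{power}) holds for any $G$. On a torus, however, the $p$-th power
map is the Frobenius morphism, and the analogue of Theorem \ref{PR}
fails. The subset $\{2\}$ of the multiplicative group is stable under
this map modulo every odd prime. For a finite-dimensional algebra, the
group of outer automorphisms is affine. So our results do not decide
whether a twisted fractionally Calabi--Yau algebra of finite global
dimension is fractionally Calabi--Yau \cite{CDIM}, \cite{HI}. The
related periodicity conjecture for self-injective algebras was recently
disproved by H.~Enomoto \cite{Eno}.

\section*{Appendix. Two facts about families}

\begin{pred}
\label{constr}
Let $T$ be a noetherian affine scheme and $A$ a smooth and proper dg
algebra over $\mathcal{O}(T)$. Let $N$ and $N'$ be perfect bimodules.
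Then the set of $t\in T$ at which the geometric fibers of $N$ and $N'$
are isomorphic is constructible. The same holds for isomorphism up to
a shift.
\end{pred}
\noindent{\bf Proof.} By noetherian induction, we may assume that $T$
is integral and replace it by a non-empty affine open subset. So we may
assume that the cohomology modules of $\RHom_{A^e}(N,N')$ are free.
They then commute with base change. Let $W\to T$ be the vector bundle
of degree zero cohomology classes. Over $W$ there is a tautological
morphism $N\to N'$. Its cone is perfect, so it vanishes on an open
subset of $W$. The required set is the image of this open subset,
which is constructible.

For the second claim, note that the fibers of $N$ and $N'$ have
cohomology in a fixed bounded range of degrees. So only finitely many
shifts have to be considered. $\Box$

\begin{pred}
\label{lift}
Let $T$ be a smooth scheme over $\bbZ$ and $u\in T$ a closed point.
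There are a ring $V$, which is the local ring of an \'etale
$\bbZ$-algebra at a maximal ideal, and a morphism $\Spec V\to T$ which
sends the closed point to $u$.
\end{pred}
\noindent{\bf Proof.} After shrinking $T$, choose an \'etale morphism
$T\to\mathbb{A}^d_{\bbZ}$. Write the residue field of $u$ as
$k=\Fp[\theta]/(\bar f)$, and lift $\bar f$ to a monic polynomial
$f\in\bbZ[\theta]$. The algebra $V_0=\bbZ[\theta,1/f']/(f)$ is \'etale
over $\bbZ$ and surjects onto $k$. Lift the $d$ coordinates of $u$ to
$V_0$. The resulting fiber product
$T\times_{\mathbb{A}^d_{\bbZ}}\Spec V_0$ is \'etale over $\bbZ$ and has
a $k$-point over $u$. Let $V$ be its local ring at that point. $\Box$

\end{document}
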